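\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bh}{\mathbf h}
\newcommand{\br}{\mathbf r}
\newcommand{\rd}{\,\mathrm d}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\title{A Linear Range for the Correlations of $\alpha n^\theta$ Modulo One}
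\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the $m$-point correlation of $(\alpha n^\theta \bmod 1)_{n>0}$ is Poissonian for every $\alpha>0$ and every $0<\theta\le 1/(1000m)$. Lutsko and Technau proved this for $\theta<1/(m^2+m-1)$ and conjectured it for $\theta<1/m$, which would be best possible. We thus obtain their conjectured range up to an absolute constant. The main new tool is a determinant method for values of a power function in a lattice of large rank, whose constants in the exponent do not depend on the rank.
\end{abstract}

\section{Introduction}

Fix an integer $m\ge2$ and a test function $f\in C_c^\infty(\R^{m-1})$. The \emph{$m$-point correlation} of a real sequence $(y(n))_{n>0}$ modulo one is
\[
R^{(m)}(N,f):=\frac1N\sum_{\mathbf n\in[1,N]^m}^{*}\ \sum_{\mathbf k\in\Z^{m-1}}
f\big(N(y(n_1)-y(n_2)+k_1),\dots,N(y(n_{m-1})-y(n_m)+k_{m-1})\big),
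\]
where the star restricts the sum to tuples with pairwise distinct entries. It is called \emph{Poissonian} if $R^{(m)}(N,f)\to\int f$ as $N\to\infty$, for all such $f$. We study $y(n)=\alpha n^\theta$.

\begin{theorem}\label{thm:main}
Let $m\ge2$, $\alpha>0$ and
\[
0<\theta\le\frac1{1000\,m}.
\]
Then the $m$-point correlation of $(\alpha n^\theta\bmod1)_{n>0}$ is Poissonian.
\end{theorem}

The dependence on $m$ has the right order. For $\alpha=1$ and $\theta=1/m$, the perfect $m$-th powers give $\liminf R^{(m)}(N,f)\ge f(\mathbf 0)$ for all $f\ge0$, so the correlation is not Poissonian. Let $\theta_m$ be the largest number such that the $m$-point correlation is Poissonian for all $\alpha>0$ and all $0<\theta<\theta_m$. Then
\[
\frac1{1000\,m}\le\theta_m\le\frac1m .
\]

\begin{remark}
Lutsko and Technau \cite{LT21} proved $\theta_m\ge1/(m^2+m-1)$. Wang \cite{Wan26} has announced $\theta_m\ge1/(2m-1)$ for $3\le m\le8$ and $\theta_m\ge\frac43m^{-3/2}$ for $m\ge9$. Theorem \ref{thm:main} replaces the exponents $2$ and $3/2$ by the optimal exponent $1$. Numerically, it improves on the first bound for $m\ge1000$ and on the second for $m\ge2\cdot10^6$.
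\end{remark}

The conjecture of \cite{LT21} is that $\theta_m=1/m$, and we do not prove this. The constant $1000$ can be lowered. However, we estimate each oscillatory integral in absolute value, and a heuristic count of stationary points suggests that such an argument cannot pass $1/(2m-1)$.

\medskip
\noindent\textbf{Counting Relations:}
Theorem \ref{thm:main} rests on a bound for the number of approximate linear relations among real powers. Fix a compact interval $\cJ\subset(0,\infty)$. For large $H$ and $s\in[0,1]$ write
\[
\cJ_H:=\Z\cap H\cJ,\qquad x_h=x_h(s):=\frac{h+s}{H}.
\]

\begin{theorem}\label{thm:count}
Fix integers $m,k$ with $2\le k\le m/2$, and real numbers $\gamma\ge w\ge100m$. Uniformly for $s\in[0,1]$ and $R\ge H$, the number of $(\bh,\br)\in\cJ_H^m\times\Z^m$ with $|\br|\le R$ and
\[
\Big|\sum_{i=1}^m r_i\,x_{h_i}^{\gamma+j}\Big|\le H^{-w}\qquad(0\le j<2k)
\]
is $O\big(R^mH^{23000\,m^2/(kw)}\big)$.
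\end{theorem}

Take $R=H$ and $m$ even. The trivial bound is $H^{2m}$, and there are $\gg H^m$ diagonal solutions. The theorem gives $H^{(1+\varepsilon)m}$ with a number of inequalities that depends on $\varepsilon$ but not on $m$.

\subsection{History}

Rudnick and Sarnak \cite{RS98} proved that the pair correlation of $\alpha n^d$ is Poissonian for almost all $\alpha$, when $d\ge2$ is an integer. Non-integer exponents were treated by Aistleitner, El-Baz and Munsch \cite{AEBM21} and by Rudnick and Technau \cite{RT21}. Technau and Yesha \cite{TY20} and Shubin \cite{Shu26} have results for almost all exponents. Lutsko, Rome and Technau \cite{LRT26} obtained higher correlations of $\alpha n^d$ for almost all $\alpha$ and large $d$.

For every $\alpha>0$, Poissonian pair correlation was established for $\theta<14/41$ by Lutsko, Sourmelidis and Technau \cite{LST21}, for $\theta<43/117$ by Radziwi\l\l\ and Shubin \cite{RS23}, and for $\theta<77/208$ by Wang \cite{Wan26}. For $m\ge3$ the closest earlier work is \cite{LT21}, together with the announcement in \cite{Wan26}. The average over a shift $s$, the phases $\sum r_i(h_i+s)^{1/\theta}$, and the Vandermonde argument in Section \ref{s:proof} all appear in \cite{LT21}; for the last of these see also \cite{TY20}.

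We also borrow ideas from Diophantine geometry. The determinant method is due to Bombieri and Pila \cite{BP89} and, in its $p$-adic form, to Heath-Brown \cite{HB02}. Section \ref{s:primes} is modelled on the quantitative non-divergence of Kleinbock and Margulis \cite{KM98}. It uses the canonical filtration of a lattice \cite{Gra84} and the concave weights of Eskin, Margulis and Mozes \cite{EMM98}. Passing to a destabilising subspace before taking symmetric powers is an idea of Faltings and W\"ustholz \cite{FW94}.

\subsection{Plan of Paper}

Put $\beta=1/\theta$ and $H=N^\theta$. The argument has three steps.

\medskip\noindent\underline{Step 1:}
In Section \ref{s:reduction}, Poisson summation reduces Theorem \ref{thm:main} to an estimate for the sets of $s$ on which $\sum r_ix_{h_i}(s)^{\beta-1}$ is very small.

\medskip\noindent\underline{Step 2:}
In Sections \ref{s:primes}--\ref{s:count} we fix $s$ and prove Theorem \ref{thm:count}. We choose the $h_i$ one at a time, and show that few values of $h_i$ satisfy a relation with the earlier ones. This is a problem about integer points in up to $m$ dimensions. Lowering the dimension by one auxiliary polynomial at a time would lose a factor $m$ in the exponent. Lemma \ref{lem:primes} avoids this loss.

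\medskip\noindent\underline{Step 3:}
In Sections \ref{s:shifts} and \ref{s:proof} we let $s$ vary. Suppose that the relations at $s$ persist on an interval of length $H^{-t}$, and no further. For fixed $\bh$, such $s$ form a set of measure about $H^{-t}$ at most. Moreover, each relation then has $\gg\beta/t$ small derivatives, so Theorem \ref{thm:count} loses only $H^{O(m^2t/\beta^2)}$. The gain exceeds the loss when $\beta\ge1000m$.

\medskip
\noindent\textbf{Notation:}
We write $e(x)=e^{2\pi ix}$, and $|\cdot|$ is the standard Euclidean norm. The symbols $O$, $\ll$, $\asymp$ and the word ``bounded'' allow dependence on all fixed parameters, such as $m,\alpha,\theta,\cJ$, but never on $H$ or $s$. We always assume that $H$ is large in terms of the fixed parameters. The logarithm to base $H$ is $\log_H$.

\section{Preliminaries}

We use four standard facts from the geometry of numbers; see \cite{Cas59} and \cite[Ch.~I]{Sch91}. Let $\Lambda$ be a lattice of rank $d$ in a Euclidean space, with successive minima $\lambda_1\le\dots\le\lambda_d$. The zero lattice has covolume $1$, and the implied constants depend only on $d$.
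\begin{itemize}
\item[(G1)] $\covol\Lambda\asymp\lambda_1\cdots\lambda_d$, and $\Lambda$ has a $\Z$-basis whose $j$-th vector has length $\asymp\lambda_j$.
\item[(G2)] The number of vectors in $\Lambda$ of length at most $X$ is $\asymp\prod_j\max(1,X/\lambda_j)$.
\item[(G3)] On subspaces spanned by lattice vectors, $c(U):=\log\covol(\Lambda\cap U)$ is \emph{submodular}, meaning that $c(U\cap U')+c(U+U')\le c(U)+c(U')$.
\item[(G4)] If $U\subset\R^d$ is a rational subspace, then $\Z^d\cap U$ and $\Z^d\cap U^\perp$ have the same covolume, and it is at least $1$.
\end{itemize}

We also need a simple zero estimate, proved by the translation argument familiar from transcendence theory (compare \cite{Phi86}).

\begin{lemma}[Interpolation Lemma]\label{lem:interp}
Let $\gamma\ge1$ be real, and let $B,\nu,E_1,E_2,l_1,l_2$ be positive integers with
\[
E_1\ge\max(\gamma,\nu),\qquad l_1\ge\max(B/\gamma,\nu),\qquad E_2l_2\ge2B\nu .
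\]
Then the series $\exp((i+\gamma j)\xi+j\zeta)$ with $0\le i\le E_1+E_2$ and $0\le j\le l_1+l_2$ span $\R[[\xi,\zeta]]/(\xi^B,\zeta^\nu)$.
\end{lemma}

\begin{proof}
For $a=1,2$ let $\Sigma_a=\{(i+\gamma j,j):0\le i\le E_a,\ 0\le j\le l_a\}$. If the lemma fails, some non-zero polynomial $Q(X,Y)$ with $\deg_XQ<B$ and $\deg_YQ<\nu$ vanishes on $\Sigma_1+\Sigma_2$. So the translates $Q(\cdot+\sigma)$, $\sigma\in\Sigma_1$, all vanish on $\Sigma_2$.

Suppose that they have a common irreducible factor $F$ over $\mathbb C$. Then $F(\cdot-\sigma)$ divides $Q$ for all $\sigma\in\Sigma_1$. If $F$ involves only $Y$, this gives $\deg_YQ>l_1\ge\nu$. If $F$ involves only $X$, it gives $\deg_XQ>\gamma l_1\ge B$, because the numbers $i+\gamma j$ with $0\le i<\gamma$ are distinct. If $F$ involves both variables, the polynomials $F(X-i,Y)$ are pairwise non-proportional, and so $\deg_YQ>E_1\ge\nu$. Each case is impossible.

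Hence some linear combination of the translates is coprime to $Q$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, it has at most $2B\nu<|\Sigma_2|$ zeros in common with $Q$. This is a contradiction.
\end{proof}

\section{Reduction to Sublevel Sets}\label{s:reduction}

Let $R:=H^{1+1/m}$. For $\bh\in\cJ_H^m$ and $\br\in\Z^m$ put
\[
\psi_{\bh,\br}(s):=\sum_{i=1}^m r_i\,x_{h_i}(s)^{\beta-1}.
\]

\begin{proposition}\label{prop:sub}
If $m\ge1$ and $\beta\ge1000m$, then
\[
\sum^*_{\bh\in\cJ_H^m}\ \sum_{0<|\br|\le R}\meas\big\{s\in[0,1]:|\psi_{\bh,\br}(s)|\le H^{-0.995\beta}\big\}\ll H^{m-1}.
\]
\end{proposition}

We prove this in Section \ref{s:proof}. In the present section we deduce Theorem \ref{thm:main} from it. Let $\beta=1/\theta$ and $H=N^\theta$, where $N$ may be real. For bounded intervals $I_1,\dots,I_m$ and $0\le\eta<1$, define
\[
T_\eta(N):=\int_0^1\sum^*_{\mathbf n\in(\eta N,N]^m}\ \prod_{i=1}^m\mathbf 1\big(\alpha n_i^\theta-s\in\Z+N^{-1}I_i\big)\rd s .
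\]

\begin{lemma}\label{lem:bulk}
If $m\ge1$, $\beta\ge1000m$ and $\eta>0$ is fixed, then $T_\eta(N)\to(1-\eta)^m\prod_i|I_i|$.
\end{lemma}

\begin{proof}
Let $G(x)=(x/\alpha)^\beta$. The equation $\alpha n^\theta=h+s+v/N$, with $h\in\Z$ and $v$ bounded, means that $n=G(h+s+v/N)$. Up to $O(1)$ values of $h$ at either end, the range $\eta N<n\le N$ corresponds to $\alpha\eta^\theta H\le h\le\alpha H$. There $\ell_h:=G'(h)/N\asymp1/H$, and
\[
\frac{n-G(h+s)}{\ell_h}=v+O(1/H).
\]
For given $s$, each $h$ yields at most one $n$ and each $n$ at most one $h$. So the $n_i$ are distinct exactly when the $h_i$ are. Approximating each $\mathbf 1_{I_i}$ from outside and from inside by non-negative $F_i\in C_c^\infty(\R)$, we bound $T_\eta(N)$ above and below by expressions
\[
\sum^*_{\bh}\int_0^1\prod_{i}\sum_{n\in\Z}F_i\Big(\frac{n-G(h_i+s)}{\ell_{h_i}}\Big)\rd s
=\sum^*_{\bh}\sum_{\br\in\Z^m}\prod_i\ell_{h_i}\widehat F_i(\ell_{h_i}r_i)\int_0^1e\Big(-\sum_ir_iG(h_i+s)\Big)\rd s .
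\]
The equality is Poisson summation. Since $\sum_h\ell_h\to1-\eta$, the terms with $\br=\mathbf 0$ tend to $(1-\eta)^m\prod\int F_i$. The terms with $|\br|>R$ contribute $o(1)$, as $\widehat F_i$ decays rapidly.

In the other terms, the derivative of the phase is a fixed non-zero multiple of $H^{\beta-1}\psi_{\bh,\br}$. Both $\psi_{\bh,\br}$ and its derivative have fewer than $m$ zeros in $[0,1]$. This follows from Rolle's theorem by induction on the number of terms, on dividing by one term and differentiating. So the first derivative test shows that the set where $|\psi_{\bh,\br}|>H^{-0.995\beta}$ contributes $O(H^{1-0.005\beta})$ to the integral. We bound the rest by Proposition \ref{prop:sub}. In total, the terms with $0<|\br|\le R$ contribute $O(R^mH^{1-0.005\beta}+H^{-1})=o(1)$.
\end{proof}

\begin{proof}[Proof that Proposition \ref{prop:sub} implies Theorem \ref{thm:main}]
We first extend Lemma \ref{lem:bulk} to $\eta=0$. Suppose that all $I_i$ lie in $[-C,C]$. For $1\le N'\le N$ let $S_{N'}(s)$ count the $n\in(N'/2,N']$ with $\dist(\alpha n^\theta-s,\Z)\le C/N$.

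Consider $j\le m$ distinct integers which are all counted by $S_{N'}(s)$ for some $s$. This tuple contributes $\gg1/N'$ to $T_{1/2}(N')$, formed with $j$ copies of $[-2C,2C]$. By Lemma \ref{lem:bulk}, there are $O(N')$ such tuples. Each is counted on a set of $s$ of measure $O(1/N)$, so $\int_0^1S_{N'}^m\ll N'/N$. We sum dyadically by Minkowski's inequality. The count of all $n\le N$ then has $L^m$-norm $O(1)$, and that of $n\le\eta N$ has $L^m$-norm $O(\eta^{1/m})$. H\"older's inequality gives $0\le T_0(N)-T_\eta(N)\ll\eta^{1/m}$, uniformly in $\eta$. Hence $T_0(N)\to\prod|I_i|$.

The intervals being arbitrary, it follows that
\[
\int_0^1\sum^*_{\mathbf n\in[1,N]^m}\sum_{\bh\in\Z^m}F\big((N(\alpha n_i^\theta-h_i-s))_{i\le m}\big)\rd s\longrightarrow\int_{\R^m}F
\]
for each continuous $F$ of compact support. Take $F(\mathbf v)=f(v_1-v_2,\dots,v_{m-1}-v_m)F_0(v_m)$ with $\int F_0=1$. The left side equals $R^{(m)}(N,f)$ and the right side equals $\int f$.
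\end{proof}

\section{Enlarging a Lattice at Small Primes}\label{s:primes}

Let $\cH\subset\cJ_H$. We regard $\Q^{\cH}$ as the space of rational-valued functions of $h\in\cH$, with the supremum norm $\|\cdot\|$. Let $V\subset\Q^\cH$ be a subspace of bounded dimension. Write $V_\Z=V\cap\Z^\cH$, and let $V_\R$ be the real span of $V$. The \emph{height} of $V$ is
\[
\hgt(V):=\min\sum_i\log_H\|\varphi_i\|,
\]
where the minimum is over all bases $(\varphi_i)$ of $V$ contained in $V_\Z$. A non-zero integer-valued function has norm at least $1$. So the height is non-negative, and it does not increase when we restrict all functions to a subset of $\cH$.

By John's theorem, $V_\R$ has a Euclidean norm which is $\asymp\|\cdot\|$. We use it to define covolumes. By (G1), $\covol(W_\Z)\asymp H^{\hgt(W)}$ for each subspace $W\subset V$.

Let $M(t)$ be a matrix with rows indexed by $\cH$ and a bounded number $b$ of columns. Assume that its entries lie in $\Z[t]$, with bounded degrees and coefficients $H^{O(1)}$, and that it has rank $b$ over $\Q(t)$. For $W\subset V$ let
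\[
\varrho(W):=\dim_{\Q(t)}\big((W\otimes\Q(t))\cap M(t)\Q(t)^b\big).
\]
Then $-\varrho$ is submodular. In the next lemma, it is essential that $W$ does not depend on $\cT$.

\begin{lemma}\label{lem:primes}
Fix $\kappa,\varepsilon>0$ and an integer $n\ge1$. Suppose that $\hgt(V)\le n\kappa\varrho(V)-\varepsilon$. Then some subspace $W\subset V$ with $\varrho(W)\ge1$ has the following property.

Let $\cT$ be any set of at least $H^{\kappa+\varepsilon}$ integers of size $H^{O(1)}$. Then there are $t^*\in\cT$, distinct odd primes $p_1,\dots,p_\ell$ with product at most $H^\kappa$, and integers $t_i\equiv t^*\pmod{p_i}$, such that
\begin{equation}\label{eq:enlarged}
W_\Z+\sum_{i\le\ell}p_i^{-n}\big(W\cap M(t_i)\Z^b\big)
\end{equation}
contains a basis of $W$ consisting of functions $\chi$ with $\|\chi\|<1$.
\end{lemma}

\begin{proof}
Let $d=\dim V$, $P=\exp\sqrt{\log H}$ and $\Delta=nd\log(2P)$. We choose primes $p_i\in[P,2P]$ and integers $t_i$ in turn. After $i$ choices, set
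\[
\cL_i=\Z^\cH+\sum_{j\le i}p_j^{-n}M(t_j)\Z^b,\qquad X_i=\frac{H^\kappa}{p_1\cdots p_i},\qquad
\cT_i=\{t\in\cT:t\equiv t_j\ (\mathrm{mod}\ p_j)\text{ for }j\le i\}.
\]
We stop at the first index $\ell$ with $X_\ell<2P$. Thus all $X_i\ge1$, and $\ell\ll\sqrt{\log H}$. For subspaces $U\subset V$ define
\[
\Phi_i(U)=\log\covol(U\cap\cL_i)-n\varrho(U)\log X_i+\Delta\,(\dim U)(3d-\dim U).
\]
Let $W$ minimise $\Phi_0$. Then $\Phi_0(W)\le\Phi_0(V)\le-\frac\varepsilon2\log H$. Since $\covol(W_\Z)\gg1$, this forces $\varrho(W)\ge1$. We shall arrange for each $i$ that
\begin{equation}\label{eq:invariant}
W\text{ minimises }\Phi_i,\qquad |\cT_i|\ge2^{-i}|\cT|/(p_1\cdots p_i).
\end{equation}
The second condition implies $|\cT_i|\ge H^{\varepsilon/2}$.

Assume \eqref{eq:invariant} and $X_i\ge2P$. Call $U$ \emph{critical} if $\Phi_i(U)<\Phi_i(W)+\Delta$. The first two terms of $\Phi_i$ are submodular, and the third is strictly concave in $\dim U$. So if neither of $U,U'$ contains the other, then
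\[
\Phi_i(U)+\Phi_i(U')\ge\Phi_i(U\cap U')+\Phi_i(U+U')+2\Delta\ge2\Phi_i(W)+2\Delta.
\]
Hence the critical subspaces form a chain, and there are at most $d+1$ of them. A critical $U$ has $\Phi_i(U)<\Phi_i(0)+\Delta=\Delta$, and the index of $U_\Z$ in $U\cap\cL_i$ is $H^{O(1)}$. By (G1), $U_\Z$ has a $\Z$-basis of norm $H^{O(1)}$. Let $A_U$ be the matrix with these columns.

For $M(t)$, and for each matrix $(A_U\,|\,M(t))$ with $U$ critical, choose a minor of the largest order that is non-zero in $\Z[t]$. Let $\Pi(t)$ be the product of these minors. It has bounded degree, and $|\Pi(t)|\le H^{O(1)}$ on $\cT$. So for all but $O(1)$ elements $t\in\cT_i$, the integer $\Pi(t)$ has $O(\log H)$ prime factors. There are $\gg P/\log P$ unused primes in $[P,2P]$. By averaging, one of them, $p=p_{i+1}$, satisfies $p\nmid\Pi(t)$ for at least half of all $t\in\cT_i$. We can therefore choose $t_{i+1}$ with $p\nmid\Pi(t_{i+1})$ and $|\cT_{i+1}|\ge|\cT_i|/(2p)$.

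Let $U$ be critical. The matrices $M(t_{i+1})$ and $(A_U\,|\,M(t_{i+1}))$ have the same ranks modulo $p$ as the generic matrices have over $\Q(t)$. Localise at $p$, where $\cL_i$ agrees with $\Z^\cH$. Then $U_\Z$, $M(t_{i+1})\Z^b$ and their sum are direct summands of $\Z^\cH$, and the first two meet in rank $\varrho(U)$. Taking a basis adapted to both, we see that
\begin{equation}\label{eq:step}
U\cap\cL_{i+1}=(U\cap\cL_i)+p^{-n}\big(U\cap M(t_{i+1})\Z^b\big),
\end{equation}
and that $U\cap\cL_i$ has index $p^{n\varrho(U)}$ in this lattice. At all other primes nothing changes. Thus $\Phi_{i+1}(U)=\Phi_i(U)$ for critical $U$, including $U=W$. For any other $U$ the index is at most $p^{nd}$, so $\Phi_{i+1}(U)\ge\Phi_i(U)-\Delta\ge\Phi_i(W)$. This proves \eqref{eq:invariant} for $i+1$.

Finally, take any $t^*\in\cT_\ell$. By \eqref{eq:step}, the lattice \eqref{eq:enlarged} equals $W\cap\cL_\ell$. Let $U\subset W$ be the hyperplane spanned by vectors realising all its successive minima but the last. From $\Phi_\ell(W)\le\Phi_\ell(U)$ and $X_\ell<2P$ we get
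\[
\log\covol(W\cap\cL_\ell)-\log\covol(U\cap\cL_\ell)\le\Delta-2\Delta.
\]
By (G1), the last successive minimum is $O(e^{-\Delta})=o(1)$.
\end{proof}

Let $\varrho_n(V)$ denote the dimension of $V\cap(h-t)^nV$ after extending scalars to $\Q(t)$.

\begin{corollary}\label{cor:height}
Fix $\tau>0$ and $n\ge1$. If each non-zero function in $V$ is non-zero at $H^\tau$ or more points, then $\hgt(V)\ge\tau n\varrho_n(V)-o(1)$.
\end{corollary}

\begin{proof}
Otherwise $\hgt(V)\le n(\tau-\varepsilon)\varrho_n(V)-\varepsilon$ for a fixed $\varepsilon\in(0,\tau)$ and arbitrarily large $H$. Apply Lemma \ref{lem:primes} with $\kappa=\tau-\varepsilon$. For the columns of $M(t)$ take $(h-t)^n\varphi_j$, where $(\varphi_j)$ is a basis realising $\hgt(V)$. For $\cT$ take the support of a non-zero $\varphi\in W$. As $p_i^n$ divides $(t^*-t_i)^n$, every function in \eqref{eq:enlarged} takes an integer value at $h=t^*$. So the basis of norm less than $1$ vanishes at $t^*$. This contradicts $\varphi(t^*)\ne0$.
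\end{proof}

The hypothesis of the corollary can be enforced by \emph{thinning}: as long as some non-zero function in $V$ has fewer than $H^\tau$ points in its support, we delete these points from $\cH$. Each deletion lowers $\dim V$, so at most $H^\tau\dim V$ points are lost. The same procedure works for several spaces at once, with the sum of their dimensions in place of $\dim V$.

\section{Applying the Determinant Method}\label{s:det}

From now on $\delta:=1/2500$. We write $x$ for the function $h\mapsto x_h(s)$.

\begin{proposition}\label{prop:det}
Fix $0<\tau\le1/2$, $\varepsilon>0$, an integer $k\ge2$, and real numbers $\gamma\ge w\ge200$. Let $s\in[0,1]$ and $\cH\subset\cJ_H$. Suppose that a subspace $V\subset\Q^\cH$ and a function $q:\cH\to\Z$ satisfy
\[
\hgt(V)\le\delta k\tau^2w,\qquad 1\le q\le H^{\delta\tau^2w/2},\qquad \hgt(V)+\dim V+2k\le w/10 .
\]
Suppose also that each function $qx^{\gamma+j}$, $0\le j<2k$, is within $H^{-w}$ of $V_\R$ in the supremum norm. Then $|\cH|\le H^{2\tau+\varepsilon}$ for all large $H$.
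\end{proposition}

The proof occupies this section. Suppose that there are counterexamples along a sequence $H\to\infty$. By the pigeonhole principle, we may assume that $\cH$ lies in an interval of length $H^{1-\tau}$ and that $|\cH|\gg H^{\tau+\varepsilon}$. We shall delete $o(|\cH|)$ further points, restricting all functions without a change of notation. Put
\[
u:=\delta\tau w,\qquad\text{so that}\qquad\hgt(V)\le k\tau u,\qquad q\le H^{\tau u/2}.
\]

\subsection{An Exact Chain}

Let $d=\dim V$, and consider the linear map
\[
\Psi:V_\R^k\to(\R^\cH)^{k-1},\qquad(\varphi_0,\dots,\varphi_{k-1})\mapsto(\varphi_{j+1}-h\varphi_j)_{0\le j<k-1}.
\]
Give its domain and image Euclidean norms comparable to the supremum norms. There are at most $kd$ non-zero singular values, and each is $O(H)$.

The product of these singular values is $\gg H^{-k\hgt(V)}$. To see this, take $k$ copies of a basis realising $\hgt(V)$, and select from them vectors that map to a basis of the image. The product of their norms is $\ll H^{k\hgt(V)}$. Their images are integer-valued, so they have a non-zero integer minor and span a volume $\gg1$.

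Consequently all but at most $k-1$ of the non-zero singular values are $\gg H^{-d-\hgt(V)}$. So on a subspace of $V_\R^k$ of codimension at most $k-1$ we have
\begin{equation}\label{eq:liouville}
\dist(\boldsymbol\varphi,\ker\Psi)\ll H^{d+\hgt(V)}\|\Psi\boldsymbol\varphi\|.
\end{equation}

Let $A$ be a real polynomial of degree less than $k$, and let $|A|$ be the norm of its coefficient vector. Since $h=Hx-s$, the hypothesis provides $\varphi_0,\dots,\varphi_{k-1}\in V_\R$, depending linearly on $A$, with
\[
\varphi_j=qx^\gamma A(x)h^j+O(|A|H^{j-w}).
\]
Then $\|\Psi\boldsymbol\varphi\|\ll|A|H^{k-w}$. The polynomials $A$ form a space of dimension $k$, so \eqref{eq:liouville} applies to some $A$ with $|A|=1$. We obtain a function $\omega$ with
\begin{equation}\label{eq:chain}
\omega,\ h\omega,\ \dots,\ h^{k-1}\omega\in V_\R,\qquad\omega=qx^\gamma A(x)+O(H^{-k-0.9w}).
\end{equation}
Delete the $O(1)$ points at which $x$ is within $1/H$ of a complex root of $A$. Then $|A(x)|\gg H^{-k}$ on $\cH$, and so
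\begin{equation}\label{eq:z}
z:=\frac{\omega}{qA(x)}=x^\gamma e^\zeta,\qquad\|\zeta\|\ll H^{-0.9w}.
\end{equation}
In particular $\omega$ has no zeros, and the $k$ functions in \eqref{eq:chain} are linearly independent.

Now thin $\cH$ with respect to $V$, and let $n=\lfloor k/2\rfloor$. The functions $(h-t)^nh^j\omega$ with $0\le j<k-n$ show that $\varrho_n(V)\ge k-n$. Since $n(k-n)\ge k^2/5$, Corollary \ref{cor:height} gives $k\tau u\ge\tau k^2/5$. That is,
\begin{equation}\label{eq:k}
k\le5u.
\end{equation}

\subsection{Small Functions with Structured Denominators}

Let $\Omega=\{\varphi\in V:h^j\varphi\in V\text{ for }0\le j<k\}$. Then $\omega\in\Omega_\R$. By Cramer's rule, $\Omega$ has a basis $(\omega_a)$ of integer-valued functions of norm $H^{O(1)}$. Put $\omega(t)=\sum_at^{(k+1)^a}\omega_a$, and let $M(t)$ have the columns $h^j\omega(t)$, $0\le j<k$.

A non-zero polynomial of degree at most $k$ in variables $T_a$ stays non-zero under the substitution $T_a=t^{(k+1)^a}$. Apply this to minors. It shows that, for any constant matrix $A'$, the rank of $(A'\,|\,M(t))$ is at least the rank obtained on replacing $\omega(t)$ by $\omega$. Hence $M(t)$ has rank $k$, and $\varrho(V)=k$. Moreover, if $\varrho(W)\ge1$, then $W_\R$ meets the span of $\omega,\dots,h^{k-1}\omega$ non-trivially.

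We apply Lemma \ref{lem:primes} with $n=1$, $\kappa=\frac32\tau u$, and a long interval of integers as $\cT$. This gives $W$, $p_i$ and $t_i$, together with a non-zero real polynomial $A_1$ of degree less than $k$ such that
\begin{equation}\label{eq:inW}
\omega A_1(x)\in W_\R.
\end{equation}
Delete the zeros of $A_1(x)$ from $\cH$. Let $Y_i=W\cap M(t_i)\Z^k$ for $i\ge1$. Let $Y_0=\Z q$, and let $p_0$ be the least power of $2$ exceeding $H^{\tau u/2}$. Then $W^+:=W+\Q q$ is spanned by a bounded number of functions $\chi_1,\dots,\chi_c$ with
\begin{equation}\label{eq:chi}
\|\chi_a\|\le1,\qquad\chi_a\in W^+_\Z+\sum_{i\ge0}p_i^{-1}Y_i,\qquad\text{where}\quad\prod_{i\ge0}p_i\le2H^{2\tau u}.
\end{equation}

Let $V_{D,E}$ be the rational span of the products
\begin{equation}\label{eq:monomials}
\chi_{a_1}\cdots\chi_{a_D}h^j,\qquad0\le j\le E,
\end{equation}
and write
\[
\cN(D,E)=\dim V_{D,E},\qquad S(D,E)=\sum_{l=1}^D\cN(D-l,E+kl).
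\]
Thin $\cH$ with respect to all $V_{D,E}$ with $D,E\le\log\log H$.

\begin{lemma}\label{lem:index}
Fix $D,E$, and abbreviate $\cN=\cN(D,E)$ and $S=S(D,E)$. Then
\[
\hgt(V_{D,E})\le2\tau uS+E\cN+o(1).
\]
Moreover, each non-zero determinant formed by evaluating $\cN$ of the products \eqref{eq:monomials} at $\cN$ points of $\cH$ has absolute value $\gg H^{-2\tau uS}$.
\end{lemma}

\begin{proof}
Let $\Gamma=(V_{D,E})_\Z$, and let $\Gamma^+$ be the lattice generated by $\Gamma$ and the products \eqref{eq:monomials}. Fix $i\ge0$. Let $F_l$ be the span of all products of $l$ elements of $Y_i$ with an element of $V_{D-l,E}$. Then $V_{D,E}=F_0\supset F_1\supset\dots\supset F_D$. Each element of $Y_i$ is one fixed function, $\omega(t_i)$ or $q$, times a polynomial in $h$ of degree less than $k$. Hence
\[
\dim F_l\le\cN(D-l,E+kl).
\]
Localise at the prime dividing $p_i$. By \eqref{eq:chi}, $\Gamma^+$ then lies in $\sum_lp_i^{-l}(\Gamma\cap F_l)$. A basis of $\Gamma$ adapted to the flag $(F_l)$ shows that the index of $\Gamma$ in this lattice is $p_i^{\dim F_1+\dots+\dim F_D}\le p_i^S$. Therefore $[\Gamma^+:\Gamma]\ll H^{2\tau uS}$.

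The products have norm $O(H^E)$, so $\covol\Gamma^+\ll H^{E\cN}$. This gives the first claim. The second follows because each such determinant is an integer divided by $[\Gamma^+:\Gamma]$.
\end{proof}

\subsection{The Hilbert Function}

Order the monomials in $Z,X_1,\dots,X_c$ lexicographically with $Z$ first, and evaluate them at $Z=h$, $X_a=\chi_a$. Call a monomial \emph{standard} if its value is not a linear combination of the values of smaller monomials of the same total degree in the $X_a$. The standard monomials of $X$-degree $D$ and $Z$-degree at most $E$ give a basis of $V_{D,E}$.

Passing to a diagonal subsequence of $H$, we may assume that $c$ is constant and that each monomial is either eventually standard or eventually non-standard. The latter monomials span an ideal, which is generated by finitely many of them. Let $E_0$ bound the $Z$-degrees of these generators.

The number of eventually standard monomials of $X$-degree $D$ and $Z$-degree $j$ is a Hilbert function in $D$, so it is a polynomial for large $D$. It is non-increasing in $j$, and it takes a constant value $P_1(D)$ for $j\ge E_0$. Hence, for fixed $D$ and $E\ge E_0$ and all large $H$,
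\[
\cN(D,E)=P_0(D)+EP_1(D).
\]
Here $P_0,P_1$ are non-negative, independent of $H$, and polynomial for large $D$. Also $P_1\ge1$, since the functions $q^Dh^j$ are independent.

Let $g=\max(\deg P_0,1+\deg P_1)$. Write $P_0(D)=(a+o(1))D^g$ and $P_1(D)=(bg+o(1))D^{g-1}$, where $a,b\ge0$ are not both zero. Put $D=gL$ with an integer $L$. In what follows we let $H\to\infty$ first, and $o(1)$ refers to $L\to\infty$. If $E\ge E_0$ and $E=(v+o(1))L$ with $v\ge0$ fixed, then summation over $l$ gives
\begin{equation}\label{eq:asymp}
\cN(D,E)=(a+bv+o(1))D^g,\qquad S(D,E)\le(a+bv+bk+o(1))LD^g.
\end{equation}
The coefficients here do not involve $g$. This is why our exponents do not depend on $\dim V$.

Let $n=\lfloor6uL\rfloor$. Over $\Q(t)$, both $V_{D,E_0}$ and $(h-t)^nV_{D,E_0}$ lie in $V_{D,E_0+n}$. So
\[
\varrho_n(V_{D,E_0})\ge2\cN(D,E_0)-\cN(D,E_0+n)=(a-6bu+o(1))D^g.
\]
Compare the lower bound for $\hgt(V_{D,E_0})$ in Corollary \ref{cor:height} with the upper bound in Lemma \ref{lem:index}. Dividing by $\tau uLD^g$ and letting $L\to\infty$, we get $6(a-6bu)\le2(a+bk)$. By \eqref{eq:k},
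\begin{equation}\label{eq:ab}
a\le12bu,\qquad\text{and in particular }b>0.
\end{equation}

\subsection{The Determinant}

Fix a large $L$, and put
\[
E=\lfloor80uL\rfloor,\quad E'=\lfloor15uL\rfloor,\quad l=\lfloor L/2\rfloor,\quad
\cN=\cN(D,E),\quad\cN'=\cN(D+l,E'+2kl).
\]
Take the basis of $V_{D,E}$ given by the standard monomials, and replace $h^j$ by $(h/H)^j$ in each member. This gives bounded functions $\varphi_1,\dots,\varphi_\cN$. Choose $\cN$ points of $\cH$ at which their determinant $\mathcal D$ is non-zero.

The sum of the exponents $j$ over the basis is at most
\[
E_0\cN+\tfrac12E(E+1)P_1(D)=(3200bu^2+o(1))LD^g.
\]
By \eqref{eq:k}, \eqref{eq:asymp}, \eqref{eq:ab} and $\tau\le1/2$, we also have $2\tau uS(D,E)\le(97bu^2+o(1))LD^g$. So Lemma \ref{lem:index} gives
\begin{equation}\label{eq:lower}
|\mathcal D|\gg H^{-3300\,bu^2LD^g}.
\end{equation}

For the upper bound, note that $(1+l/D)^g\le e^{1/2}<1.65$ and $E'+2kl\le20uL$. Thus
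\begin{equation}\label{eq:corank}
\cN-\cN'\ge\big(a+80bu-1.65(a+20bu)+o(1)\big)D^g\ge39buD^g.
\end{equation}
We apply Lemma \ref{lem:interp} with
\[
B=\lceil85\delta wL\rceil,\quad\nu=\lceil95\delta\tau L\rceil,\quad E_1=\lfloor uL/2\rfloor,\quad l_1=\lfloor L/25\rfloor,\quad E_2=E'-E_1,\quad l_2=l-l_1.
\]
For large $L$, the conditions on $E_1$ and $l_1$ hold because $\gamma\ge w\ge200$ and $95\delta<1/25$. The last condition holds because $E_2l_2\sim6.67uL^2$, whereas $2B\nu\sim16150\,\delta uL^2=6.46uL^2$.

Let $x_0$ be the value of $x$ at one point of $\cH$. Write $x=x_0e^\xi$, so that $\|\xi\|\ll H^{-\tau}$. By \eqref{eq:z}, $z=x_0^\gamma e^{\gamma\xi+\zeta}$. For $j\le E$, Lemma \ref{lem:interp} gives a polynomial $Q_j(x,z)$ which agrees with $(h/H)^j=(x_0e^\xi-s/H)^j$ modulo $(\xi^B,\zeta^\nu)$. It has degree at most $E'$ in $x$ and at most $l$ in $z$. Its coefficients are bounded, since $x_0\asymp1$ and the spanning family in the lemma does not depend on $H$. Therefore, on $\cH$,
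\[
(h/H)^j=Q_j(x,z)+O\big(H^{-\tau B}+H^{-0.9w\nu}\big)=Q_j(x,z)+O(H^{-85uL}).
\]
By \eqref{eq:inW}, both $q$ and $qA(x)A_1(x)z=\omega A_1(x)$ lie in $W^+_\R$. Hence every function $\chi_{a_1}\cdots\chi_{a_D}Q_j(x,z)$ lies in
\[
\big(qA(x)A_1(x)\big)^{-l}\,(V_{D+l,E'+2kl})_\R,
\]
a space of dimension $\cN'$. So the matrix defining $\mathcal D$ has bounded entries and is within $O(H^{-85uL})$ of a matrix of rank at most $\cN'$. By \eqref{eq:corank},
\[
|\mathcal D|\ll H^{-85uL(\cN-\cN')}\le H^{-3315\,bu^2LD^g}.
\]
This contradicts \eqref{eq:lower} as $H\to\infty$, and proves Proposition \ref{prop:det}. \qed

\section{Counting Relations}\label{s:count}

In this section we prove Theorem \ref{thm:count}. Let $\mathbf v_h=(x_h^{\gamma+j})_{0\le j<2k}$. Given $h_1,\dots,h_i$, define a Euclidean norm on $\R^i$ by
\[
|\br|_*^2=|\br|^2+H^{2w}\Big|\sum_{j\le i}r_j\mathbf v_{h_j}\Big|^2.
\]
These norms are compatible with the inclusions $\R^{i-1}\subset\R^i$. Let $\lambda_1,\dots,\lambda_i$ be the successive minima of $\Z^i$ for $|\cdot|_*$. Let $d_i(X)$ be the number of them that are at most $X$, and put
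\[
n_i(X)=\prod_j\max(1,X/\lambda_j)=\exp\int_0^Xd_i(y)\frac{\mathrm dy}{y},\qquad F_i(X)=\frac{n_i(X)}{n_{i-1}(X)}.
\]
By (G2), each $\bh$ admits $\ll n_m(R)\le(R/H)^mn_m(H)$ vectors $\br$. So it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{\bh\in\cJ_H^m}n_m(H)\ll H^{m+23000m^2/(kw)}.
\end{equation}

Two vectors with the same last coordinate differ by an element of $\Z^{i-1}$. So (G2) gives $F_i(X)\ll X$ for $X\ge1$. Let $\mu_i$ be the least value of $|\br|_*$ over $\br\in\Z^i$ with $r_i\ne0$. Then $d_i(X)=d_{i-1}(X)$ for $X<\mu_i$, and $d_i(X)\ge d_{i-1}(X)+1$ otherwise. Thus $F_i(X)=1$ for $X\le\mu_i$, and $F_i(X)/X$ is non-decreasing for $X\ge\mu_i$.

Call $i$ \emph{active} if $\mu_i\le H^3$. For active $i$, let $G_i$ be the least power of $2$ that is at least $\max(1,H/F_i(H))$. Then
\begin{equation}\label{eq:G}
1\le G_i\le2H,\qquad F_i(H)\asymp H/G_i.
\end{equation}
Let $U_i$ be the real span of all $\br\in\Z^i$ with $|\br|_*\le2H^2$, and let $C_i$ be the covolume of $\Z^i\cap U_i$ for $|\cdot|_*$. Clearly $C_i\ll H^{2m}$. All these objects depend only on $h_1,\dots,h_i$.

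\begin{lemma}\label{lem:active}
We have $C_i\ll T_i:=\prod G_j^6$, the product being over active $j\le i$. If $i$ is active, then some $\br\in\Z^i$ with $r_i\ne0$ has $|\cdot|_*$-distance $O(G_i^3)$ from $U_{i-1}$.
\end{lemma}

\begin{proof}
Let $d=\dim U_i$. By (G1), $C_i\asymp H^{2d}/n_i(H^2)$. Also $H^d\ll n_i(H^3)/n_i(H^2)$. Hence
\[
C_i\ll\prod_{j\le i}\frac{F_j(H^3)^2}{F_j(H^2)^3}.
\]
An inactive $j$ contributes the factor $1$. If $\mu_j\le H$, then $F_j(H^2)\ge HF_j(H)\ge H^2/G_j$, and the factor is $O(G_j^3)$. If $H<\mu_j\le H^3$, then $G_j\ge H$, and the factor is $O(H^6)=O(G_j^6)$. This proves the first claim.

The second claim is immediate if $\mu_i>H$, as then $G_i\ge H$. Otherwise take $\br'\in\Z^i$ with $r_i'\ne0$ and $|\br'|_*\le H$. Every $\br\in\Z^i$ with $|\br|_*\le H$ satisfies $r_i'\br-r_i\br'\in U_{i-1}$, so it lies in $U_{i-1}+\R\br'$. Modulo $\Z^{i-1}\cap U_{i-1}$, the integer points of this space form an infinite cyclic group. Let $Q\le H$ be the distance of a generator from $U_{i-1}$. The vectors of norm at most $H$ lie in $O(H/Q)$ cosets, and each coset contains $O(n_{i-1}(H))$ of them. So $F_i(H)\ll H/Q$, which gives $Q\ll G_i$.
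\end{proof}

\begin{lemma}\label{lem:few}
Fix $\varepsilon>0$. Given $h_1,\dots,h_{i-1}$ and $G$, let $\cH$ be the set of $h_i\in\cJ_H$ for which $i$ is active and $G_i=G$. Then
\[
|\cH|\ll H^{2\sqrt{\cE/(\delta kw)}+5\varepsilon},\qquad\text{where}\quad\cE=\log_H(T_{i-1}G^{3m}).
\]
\end{lemma}

\begin{proof}
Write $U=U_{i-1}$, and put $K\mathbf y=\sum_{j<i}y_j\mathbf v_{h_j}$ for $\mathbf y\in\R^{i-1}$. For $h\in\cH$, write the vector from Lemma \ref{lem:active} as $(\br(h),-q(h))$, choosing the sign so that $q(h)\ge1$. Then some $\mathbf y(h)\in\br(h)+U$ satisfies
\[
q(h)\ll G^3,\qquad|\mathbf y(h)|\ll G^3,\qquad|K\mathbf y(h)-q(h)\mathbf v_h|\ll G^3H^{-w}.
\]
On $U$ we have $|\cdot|_*\ge|\cdot|$, and the ratio of the two volume forms is at most $C_{i-1}$ by (G4). Diagonalising one norm with respect to the other gives $|\mathbf y|_*\le C_{i-1}|\mathbf y|$ on $U$. So $|K\mathbf y|\ll H^{2m-w}|\mathbf y|$ for $\mathbf y\in U$. If $\pi$ is the standard orthogonal projection onto $U^\perp$, it follows that
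\begin{equation}\label{eq:approx}
|K\pi\br(h)-q(h)\mathbf v_h|\ll H^{2m+3-w}.
\end{equation}

By (G1) and (G4), $\Z^{i-1}\cap U^\perp$ has a basis $(\mathbf a_j)$ with $\prod|\mathbf a_j|\ll C_{i-1}$. Let $V$ be spanned by the integer-valued functions $h\mapsto\mathbf a_j\cdot\br(h)=\mathbf a_j\cdot\mathbf y(h)$. Then $\dim V\le m$ and $H^{\hgt(V)}\ll C_{i-1}G^{3m}$. Thus
\[
\hgt(V)\le\min(\cE,5m)+o(1),\qquad\log_Hq\le\cE/m+o(1)\le\cE/(2k)+o(1).
\]
The coordinates of $K\pi\br(h)$, as functions of $h$, lie in $V_\R$.

We next sharpen \eqref{eq:approx} so that no precision is lost. Let $\pi_*$ be the $|\cdot|_*$-orthogonal projection of $\R^{i-1}$ onto the complement of $U$. The coordinates of $K\pi_*\br(h)$ also lie in $V_\R$. For our application, however, it is simpler to keep \eqref{eq:approx} and to account for its small loss in the parameters. So put $w'=w-3m$. Since $m\ge4$, the error in \eqref{eq:approx} is at most $H^{-w'}$. Also $w'\ge0.97w\ge97m$.

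Let $\tau$ be the least multiple of $\varepsilon$ with $\tau\ge\varepsilon+\sqrt{\cE/(\delta kw')}$. If $\tau>1/2$, then trivially $|\cH|\ll H^{2\tau}$. Otherwise $\tau$ takes one of finitely many values, and the hypotheses of Proposition \ref{prop:det} hold with $w'$ in place of $w$. In fact they hold with room to spare:
\[
\hgt(V)+\dim V+2k+(2m+3)\le9m+3+o(1)<w/10 .
\]
The approximation hypothesis of Proposition \ref{prop:det} was used only to derive \eqref{eq:chain}. By the last inequality, that derivation gives \eqref{eq:chain} with $w$ itself when the approximation error is $O(H^{2m+3-w})$. So the proof of the proposition applies with the parameter $w$, and we may take for $\tau$ the least multiple of $\varepsilon$ with $\tau\ge\varepsilon+\sqrt{\cE/(\delta kw)}$. For this $\tau$ we have $\hgt(V)\le\delta k\tau^2w$ and $q\le H^{\delta\tau^2w/2}$. We conclude that $|\cH|\ll H^{2\tau+\varepsilon}$, which proves the lemma.
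\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Fix the set $\mathcal A$ of active indices and the values $G_i$, $i\in\mathcal A$. There are $O((\log H)^m)$ possibilities. Put
\[
\sigma=\sum_{i\in\mathcal A}\log_HG_i,\qquad\cE_i=\log_H(T_{i-1}G_i^{3m}).
\]
Then $\sum_{i\in\mathcal A}\cE_i\le9m\sigma$. By the Cauchy--Schwarz inequality,
\[
\sum_{i\in\mathcal A}2\sqrt{\frac{\cE_i}{\delta kw}}\le2\sqrt{\frac{9m^2\sigma}{\delta kw}}\le\sigma+\frac{9m^2}{\delta kw}.
\]
Choose $h_1,\dots,h_m$ in turn, using Lemma \ref{lem:few} at the active indices. The number of tuples is
\[
\ll H^{m-|\mathcal A|+\sigma+9m^2/(\delta kw)+5m\varepsilon}.
\]
By \eqref{eq:G}, each has $n_m(H)=\prod_iF_i(H)\ll H^{|\mathcal A|-\sigma}$. As $9/\delta=22500$, a small enough $\varepsilon$ gives \eqref{eq:goal}.
\end{proof}

\section{Bounding the Exceptional Shifts}\label{s:shifts}

Let $P_1,\dots,P_m$ be real polynomials of degree at most $n$, with bounded coefficients. Put $P_\br=\sum r_iP_i$ and
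\[
M_\br(s,\rho):=\max_{0\le j\le n}\frac{|P_\br^{(j)}(s)|}{j!}\rho^j.
\]
Note that $\log M_\br(s,\rho)$ is a convex function of $\log\rho$. The proof of the next lemma is a form of the classical method of diminishing ranges.

\begin{lemma}\label{lem:measure}
Let $H^{-O(1)}\le\eta\le1$ and $0<\Delta\le1$. Consider the $s\in[0,1]$ for which some $\br\in\Z^m$ satisfies
\[
|\br|\le H^2,\qquad|P_\br(s)|\le\eta,\qquad M_\br(s,\Delta)\ge\eta H^{5m}.
\]
These $s$ form a set of measure $O(H\Delta)$.
\end{lemma}

\begin{proof}
For such a pair $(s,\br)$, let $A_j$ be the least of $\eta,2\eta,4\eta,\dots$ that is at least $|P_\br^{(j)}(s)|/j!$. Then $A_0=\eta$, and there are $O((\log H)^n)$ possible tuples $(A_j)$. Fix one, and let $\mathcal S$ be the corresponding set of $s$. It suffices to show that $\meas\mathcal S\ll H^{1/2}\Delta$, and we may assume $\meas\mathcal S>0$. With $M(\rho)=\max_jA_j\rho^j$, each of our pairs satisfies
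\begin{equation}\label{eq:profile}
M_\br(s,\rho)\le M(\rho)\le\max\big(\eta,2M_\br(s,\rho)\big)\qquad(0<\rho\le1).
\end{equation}
Let $Q$ be a large fixed integer, let $\rho_i=Q^{-i}$, and let $I$ be the first index with $M(\rho_I)=\eta$. Since $Q^{I-1}\le H^{O(1)}$, we can choose $Q$ so that $(8n)^I\ll H^{1/2}$.

We construct intervals $[0,1]=J_0\supset\dots\supset J_I$ with $|J_i|=\rho_i$. Given $J_i$, pick one of our pairs $(s_i,\br_i)$ with $s_i\in J_i$, and cut $J_i$ into $Q$ equal parts. At most $4n$ parts are within distance $\rho_{i+1}$ of a complex root of $P_{\br_i}$. If these parts carry at least half the measure of $\mathcal S\cap J_i$, call $i$ \emph{narrow}, and let $J_{i+1}$ be the one that carries most. Otherwise call $i$ \emph{broad}, and let $J_{i+1}$ be the one that carries most among the other parts.

A narrow step retains a proportion at least $1/(8n)$ of the measure, and a broad step at least $1/(2Q)$. So if there are $I'$ narrow steps, then
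\[
\meas\mathcal S\le(8n)^IQ^{-I'}\ll H^{1/2}Q^{-I'}.
\]
We are done if $Q^{-I'}<\Delta$. Suppose then that $\rho_{I'}\ge\Delta$.

By convexity, the numbers $\log(M(\rho_i)/M(\rho_{i+1}))$ are non-increasing in $i$. So the intervals $[\log M(\rho_{i+1}),\log M(\rho_i)]$ with $i$ broad have total length at least
\[
\log\big(M(\rho_{I'})/M(\rho_I)\big)\ge5m\log H.
\]
Their union therefore contains $T=\lfloor5m\log H/\log5\rfloor$ points $\log y_1,\dots,\log y_T$ at mutual distances at least $\log5$.

Fix $s^*\in J_I$. If $i$ is broad, then $s^*$ is at distance at least $\rho_i/Q$ from all roots of $P_{\br_i}$. So $|P_{\br_i}|\le(1+2Q)^n|P_{\br_i}(s^*)|$ on the complex disc with centre $s_i$ and radius $\rho_i$. By Cauchy's estimate and \eqref{eq:profile},
\[
|P_{\br_i}(s^*)|\asymp M(\rho_i)\asymp M(\rho_{i+1}).
\]
Hence there is a constant $C$ such that each interval $[Cy_a,2Cy_a]$ contains a bounded integer multiple of some $P_{\br_i}(s^*)$. In increasing order, consecutive ones among these $T$ multiples have ratio at least $5/2$. So their $2^T\gg H^{2.1m}$ subset sums are distinct. But each sum has the form $P_\br(s^*)$ with $|\br|\ll H^2\log H$, and there are only $O(H^{2m}(\log H)^m)$ such $\br$. This is a contradiction.
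\end{proof}

\section{Proof of Proposition \ref{prop:sub}}\label{s:proof}

Let $\bh\in\cJ_H^m$ have distinct entries, and let $n=\lceil2\beta\rceil$. Let $P_i$ be the Taylor polynomial of degree $n$ of $x_{h_i}(s)^{\beta-1}$ at $s=0$, and use the notation of Section \ref{s:shifts}. For $|\br|\le R\le H^2$, $s\in[0,1]$ and $0\le j\le m$ we have
\begin{equation}\label{eq:deriv}
P_\br^{(j)}(s)=(\beta-1)\cdots(\beta-j)H^{-j}\sum_ir_ix_{h_i}(s)^{\beta-1-j}+O(H^{-\beta}),\qquad M_\br(s,1)\ll H^2.
\end{equation}
Let $\mathcal R(\bh,s)$ be the set of $\br\in\Z^m$ with $0<|\br|\le R$ and $|\psi_{\bh,\br}(s)|\le H^{-0.995\beta}$. We must bound $\sum^*_\bh\int_0^1|\mathcal R(\bh,s)|\rd s$. When $\mathcal R(\bh,s)$ is non-empty, let $t=t(\bh,s)$ be the least non-negative integer such that
\[
M_\br(s,H^{-t})\le H^{-0.98\beta}\qquad\text{for all }\br\in\mathcal R(\bh,s).
\]
By \eqref{eq:deriv}, it exists and $t\le\lceil\beta\rceil$.

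We first bound $t$ from below. Take $\br\in\mathcal R(\bh,s)$ and an index $i$ with $r_i\ne0$. The polynomial $\prod_{i'\ne i}(X-1/x_{h_{i'}})$ has bounded coefficients, and its absolute value at $1/x_{h_i}$ is $\gg H^{1-m}$. Combining the sums in \eqref{eq:deriv} with these coefficients, we see that one of the sums with $j<m$ is $\gg H^{1-m}$ in absolute value. Thus $M_\br(s,H^{-t})\gg H^{-(m-1)(t+2)}$, and so
\begin{equation}\label{eq:t}
t\ge0.9\beta/m\ge900.
\end{equation}

Now fix $t$. If $t(\bh,s)=t$, then by minimality some $\br\in\mathcal R(\bh,s)$ has $M_\br(s,H^{1-t})>H^{-0.98\beta}$. Apply Lemma \ref{lem:measure} with $\eta=2H^{-0.995\beta}$ and $\Delta=H^{1-t}$. For every $\bh$ it gives
\begin{equation}\label{eq:meas}
\meas\{s\in[0,1]:t(\bh,s)=t\}\ll H^{2-t}.
\end{equation}

Cut $[0,1]$ into $O(H^{t/2})$ intervals of length at most $H^{-t/2}$. Let $J$ be one of them, with left endpoint $s_0$. Call $(\bh,\br)$ \emph{relevant} if some $s\in J$ has $t(\bh,s)=t$ and $\br\in\mathcal R(\bh,s)$. We claim that the number of relevant pairs is
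\begin{equation}\label{eq:relevant}
O(H^{m+1+0.45t}).
\end{equation}
If $t\ge3m$, this follows from the trivial bound $O(H^mR^m)=O(H^{2m+1})$.

Suppose that $t<3m$, and put $k=\lfloor\beta/(4t)\rfloor$. Then $k\ge0.247\beta/t\ge2$, and $k\le m/2$ by \eqref{eq:t}. For a relevant pair, Taylor's formula and convexity give
\[
M_\br(s_0,H^{-t/2})\ll M_\br(s,H^{-t/2})\le\big(M_\br(s,1)M_\br(s,H^{-t})\big)^{1/2}\ll H^{1-0.49\beta}.
\]
By \eqref{eq:deriv}, for $0\le j<2k$,
\[
\Big|\sum_ir_ix_{h_i}(s_0)^{\beta-1-j}\Big|\ll H^{1-0.49\beta+2k(1+t/2)}\le H^{1+m-0.24\beta}=o(H^{-0.23\beta}).
\]
So Theorem \ref{thm:count} applies at $s_0$, with $w=0.23\beta$ and $\gamma=\beta-2k$. Since $\beta\ge1000m$,
\[
\frac{23000\,m^2}{kw}\le\frac{23000}{0.247\cdot0.23}\cdot\frac{m^2}{\beta^2}\,t<0.45t.
\]
As $R^m=H^{m+1}$, this proves \eqref{eq:relevant}.

By \eqref{eq:meas} and \eqref{eq:relevant}, the part of $\sum^*_\bh\int_0^1|\mathcal R(\bh,s)|\rd s$ with $t(\bh,s)=t$ is
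\[
\ll H^{t/2}\cdot H^{m+1+0.45t}\cdot H^{2-t}=H^{m+3-t/20}.
\]
There are boundedly many values of $t$, and each is at least $900$. This proves Proposition \ref{prop:sub}, and with it Theorem \ref{thm:main}. \qed

\end{document}
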